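# Coexistence in the long-range rock-paper-scissors model on $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rock-paper-scissors model on $\mathbb Z^2$ with a smooth dispersal kernel of finite range $R$, without mutation or stirring. We prove that the three species coexist for all large $R$, provided that the invasion rates differ by less than a factor 4. As $R\to\infty$, the stationary distribution that we construct converges to the product measure at the mean-field fixed point, even though this point is not attracting. The proof combines a forgetful description of the model with a comparison to site percolation.

## 1 Introduction and main results

The rock-paper-scissors model describes three species that invade each other cyclically. It goes back to Tainaka [12] and to Bramson and Griffeath [2]. We consider the following version.

Each vertex of $\mathbb Z^2$ carries one of the species $0,1,2$, counted modulo 3. Fix an even $C^\infty$ probability density $p$ on $\mathbb R^2$ that is positive precisely on the open unit disc, and an integer $R$, the *range*. Let $f_i(x)$ be the fraction of species $i$ around $x$, where the vertex $y$ has weight $p((y-x)/R)$. A vertex $x$ of species $i-1$ changes to species $i$ at rate $\beta_if_i(x)$. The $\beta_i$ are positive, and we scale time so that their sum is 1.

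**Definition 1.1** *The species* coexist *if there is a translation invariant stationary distribution under which, almost surely, each species occupies infinitely many vertices.*

For $a,b\in\mathbb R^3$, let $Q(a,b)_i=\beta_ia_{i-1}b_i-\beta_{i+1}a_ib_{i+1}$. The mean-field equation $\dot a=Q(a,a)$ has the fixed point $\rho$ given by $\rho_i=\beta_{i-1}$, and it conserves the *amplitude*
$$H(a)=\sum_i\rho_i\log(\rho_i/a_i).$$
All other interior orbits are therefore periodic.

With nearest-neighbour interaction and equal rates, the model on $\mathbb Z$ clusters [8]. In the plane, simulations indicate coexistence [6, 12], and the question is among the open problems in Durrett's survey [4]. The standard method for proving coexistence [7] needs a limiting equation that pushes the densities away from zero. It covers certain weak-selection games with an attracting fixed point [5], but it fails here, since arbitrarily small errors can carry the densities from orbit to orbit until a species is lost. To our knowledge, coexistence has not been proved for any finite-range kernel.

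Our approach comes from the work of Gillett, Meester and Nuyens [9] on Bak-Sneppen avalanches, which builds on [10]. They replace the value at each vertex by a distribution, update it according to what the vertex has been exposed to, and extract a site percolation process from the remaining randomness. In our model, forgetting the species gives every vertex a finite amplitude. The following elementary inequality, with which we begin, says that two interacting vertices can only lower their total amplitude. We assume throughout that
$$\beta_i<4\beta_{i+1}\quad\text{for all }i,\tag{1}$$
and $|\cdot|$ denotes the $\ell^1$ norm on $\mathbb R^3$.

**Proposition 1.2** *For positive probability vectors $a,b$, let $J(a,b)=\nabla H(a)\cdot Q(a,b)$ and $\mathcal D=-J(a,b)-J(b,a)$. Then*
$$\mathcal D\ge c|a-b|^2,\qquad J(a,b)\le\min\{1,C\sqrt{\mathcal D}\},$$
*where $c,C>0$ depend only on the rates.*

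**Proof:** Put $\gamma_j=\beta_j\beta_{j+1}$, $\lambda_j=b_j/a_j$ and $d_j=b_j-a_j$. Then
$$J(a,b)=\sum_j\gamma_j(b_j-a_j\lambda_{j+1})\le1,\qquad \mathcal D=\sum_j\gamma_jS_j,$$
where $S_j=(1-\lambda_{j+1}^{-1})(a_j\lambda_{j+1}-b_j)$. We shall bound both $J(a,b)$ and $J(b,a)$, so after rotating the indices and possibly exchanging $a$ and $b$, we may assume $d_0,d_1\ge0\ge d_2$.

The numbers $\alpha_0=1-\lambda_0^{-1}$, $\alpha_1=1-\lambda_1^{-1}$ and $\alpha_2=1-\lambda_2$ lie in $[0,1)$. Since $d_0=b_0\alpha_0$, $a_2\ge b_2+d_0$ and $\alpha_2\ge d_1$, we have
$$S_0\ge\frac{b_0\alpha_1(\alpha_1-\alpha_0)}{1-\alpha_0},\qquad S_1\ge\max\{b_1\alpha_2^2,d_1^2\},\qquad S_2\ge b_2\alpha_0^2+\frac{b_0\alpha_0^2}{1-\alpha_0}.$$
By (1), the form $\gamma_2\alpha_0^2-\gamma_0\alpha_0\alpha_1+\gamma_0\alpha_1^2$ is positive definite. Hence
$$\mathcal D\ge c\,(b_0\alpha_0^2+b_0\alpha_1^2+b_1\alpha_2^2+b_2\alpha_0^2+d_1^2).$$
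This gives the first claim. The second follows from $J(a,b)\le|a-b|+b_1\alpha_2$ and $J(b,a)\le|a-b|+b_0\alpha_1+b_2\alpha_0$. $\Box$

Our main result is the following. It includes the classical case of equal rates.

**Theorem 1.3** *Under (1), the species coexist for all sufficiently large $R$. The stationary distributions $\nu_R$ can be chosen such that $\int|f(0)-\rho|\,d\nu_R\to0$ as $R\to\infty$.*

Under $\nu_R$, any fixed set of vertices thus evolves, in the limit, as a set of independent Markov chains with rates $\beta_i\rho_i$. Such a chain has the unique stationary law $\rho$, which yields a corollary.

**Corollary 1.4** *As $R\to\infty$, $\nu_R$ converges weakly to the product measure with marginals $\rho$.*

Section 2 contains the forgetful construction. In Section 3 we define regular space-time points and show that they percolate. Section 4 describes the dynamics near regular points, and in Section 5 we deduce a barrier principle and prove Theorem 1.3. Section 6 discusses the limits of the method.

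## 2 A forgetful construction of the model

We rescale the lattice to $\Lambda=R^{-1}\mathbb Z^2$ and set
$$N=R^2,\qquad m=\log^2N,\qquad\tau=\lceil N^{0.001}\rceil,\qquad L=N^{0.501}.$$
From now on, $x$ denotes a point of $\mathbb Z^2\subset\Lambda$, and $B(z,\ell)$ is a disc. Write $\langle g,g'\rangle=N^{-1}\sum_{y\in\Lambda}g(y)\cdot g'(y)$, and
$$Pg(y)=\langle p(y-\cdot),g\rangle/\langle p(y-\cdot),1\rangle,\qquad y\in\mathbb R^2.$$
We identify species $i$ with the unit vector $e_i$. The configuration $\eta$ then satisfies
$$d\eta=Q(\eta,f)\,dt+dM,\qquad f=P\eta,\tag{2}$$
where the $M(y,\cdot)$ are orthogonal martingales whose increments over unit time are bounded. We measure fields in the weak norms
$$\|\zeta\|_x=\sup\{|\langle\zeta,g\rangle|:\ \|g\|_{C^2}\le1,\ \operatorname{supp}g\subset B(x,5)\}.$$

As initial state we take vertical stripes, arranged so that in any $n$ consecutive columns, species $i$ occurs $n\rho_i+O(1)$ times. Summation by parts gives $\|\eta(0)-\rho\|_x\le CN^{-1/2}$. For $t<0$ we put $\eta=\rho$ and $M=0$, and we let $M(0)=\eta(0)-\rho$. Then (2) holds at all times.

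The local noise is measured by
$$\mu(x,n)=\sup_{0\le s\le1}\|M(n+s)-M(n)\|_x.$$
Expanding $g$ in a trigonometric basis $(\phi_k)$ on a square gives $\|\zeta\|_x^2\le C\sum_k(1+|k|)^{-4}|\langle\zeta,1_{B(x,5)}\phi_k\rangle|^2$. By the Burkholder-Davis-Gundy inequality, every moment of $N\mu(x,n)^2$, given the history $\mathcal F_n$, is therefore uniformly bounded.

We now forget the species. Let $\Gamma_y(s,t)$ be the propagator of the linear equation $\dot a=Q(a,f(y,t))$. It is the transition matrix of a three-state chain with rates $\beta_if_i(y,t)$. Assign to $y$ the distribution
$$u(y,t)=\Gamma_y(t-m,t)\rho .$$
This is the law of a test vertex that has been exposed to the environment of $y$ for the last $m$ time units. Unlike in [9], it is not an exact conditional law, and we have to control the error $\zeta=\eta-u$. Put $v=Pu$ and
$$Z(x,t)=\|\zeta(t)\|_x,\qquad D(x,t)=\langle1_{B(x,5)},|u(t)-\bar u|^2\rangle,\qquad E=D+Z^2+1/N,$$
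where $\bar u$ is the mean of $u(t)$ over $B(x,5)\cap\Lambda$. We call $E$ the *energy*. Since $p$ is smooth,
$$|g-\bar u|+|\nabla g|+|\nabla^2g|\le C\sqrt{E(x,t)}\quad\text{on }B(x,4),\qquad g\in\{f,v\}.\tag{3}$$

All statements below are for $N$ sufficiently large, and $o(1)$ refers to $N\to\infty$. Constants that depend on the parameter $\delta$ of the next proposition are marked as such.

**Proposition 2.1** *Suppose that all $f_i\ge\delta$ on $B(x,5)\times[t-m,t]$, and let $\Theta(x,t)=\int_0^me^{-c_\delta s}\sqrt{E(x,t-s)}\,ds$. Then at time $t$:*

*(a) $u_i\ge c_\delta$ and $|\partial_tu-Q(u,f)|\le N^{-10}$ on $B(x,5)$;*

*(b) $|\nabla u|+|\nabla^2u|\le C_\delta\Theta$ and $|f-u|\le C_\delta(\Theta+\sqrt E)$ on $B(x,4)$;*

*(c) $Z(x,t)\le C_\delta\sum_{t-m-1\le n\le t}e^{-c_\delta(t-n)}\mu(x,n)+N^{-10}$.*

**Proof:** The transition matrices over unit time have entries at least $c_\delta$. So $\Gamma_y(s,t)$ contracts vectors with sum zero exponentially fast. This gives (a), because $\partial_tu=Q(u,f)-\Gamma(t-m,t)Q(\rho,f(t-m))$.

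Next, use the formula
$$\partial_y\Gamma(s,t)a=\int_s^t\Gamma(s',t)\,Q\big(\Gamma(s,s')a,\partial_yf(s')\big)\,ds'$$
and its derivative. The values of $Q$ have sum zero, so together with (3) this gives (b). It also shows that, on vectors with sum zero, $\Gamma_y(s,t)$ and $\partial_s\Gamma_y(s,t)$ have $C^2$ norm in $y$ at most $C_\delta e^{-c_\delta(t-s)}$.

Finally, solving (2) pathwise yields
$$\zeta(t)=\Gamma(t-m,t)(\eta(t-m)-\rho)+\int_{t-m}^t\Gamma(s,t)\,dM(s).$$
Integration by parts on each unit interval gives (c). $\Box$

## 3 The construction of the percolation process

### 3.1 Intuition

Think of each part of the plane as an oscillator, with an amplitude and a phase. Noise raises the amplitude at a rate of order $1/N$, while spatial differences lower it, by Proposition 1.2. Because the period depends on the amplitude, noise also drives the oscillators out of step. In two dimensions this effect diverges logarithmically, so the net drift is towards $\rho$. Stabilisation by desynchronisation was proposed, non-rigorously, by Abta, Schiffer and Shnerb [1].

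Let $\omega(h)$ be the inverse period of the orbit $\{H=h\}$. It is real analytic on $(0,\infty)$. It tends to $0$ as $h\to\infty$, since along an orbit $|\frac d{dt}\log a_i|\le1$ and each $a_i$ passes through $\rho_i$. Hence there are arbitrarily small $h_0\le1/2$, and $\sigma\in(0,h_0/4)$, such that
$$\omega'\ne0\quad\text{on }[h_0-4\sigma,h_0+4\sigma].$$
Fix such a pair. Constants may depend on it, and on $p$ and the rates.

### 3.2 Noise in a synchronised region

Call $(x,n)\in\mathbb Z^2\times\mathbb Z$ *flat* if there is a probability vector $a$ with $|H(a)-h_0|\le3\sigma$ such that $\|\eta(n)-a\|_{x'}\le N^{-1/3}$ whenever $|x'-x|\le m$.

**Proposition 3.1** *For every $K$ there is an integer $T$ such that, if $n\ge0$ and $(x,n)$ is flat, then*
$$\mathbb E\big[\min\{N|\nabla f(x,n+t)|^2,\log N\}\,\big|\,\mathcal F_n\big]\ge K,\qquad T\le t\le T+1.$$

**Proof:** Shift $(x,n)$ to $(0,0)$, and consider bounded $t$. Let $a(t)$ be the mean-field orbit started from $a$, and put $\psi=\eta-a(t)$. Then
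$$d\psi=\big(\mathcal L_t\psi+Q(\psi,P\psi)\big)dt+dM,\qquad\mathcal L_t\psi=Q(\psi,a(t))+Q(a(t),P\psi).$$
With $\|\psi\|_x^+=\max_{|x'-x|\le6}\|\psi\|_{x'}$, which is bounded, we have
$$\|\mathcal L_t\psi\|_x\le C\|\psi\|^+_x,\qquad\|Q(\psi,P\psi)\|_x\le C(\|\psi\|_x^+)^2.$$
Gronwall's inequality gives $\mathbb E\sum_xe^{-|x|}\|\psi(t)\|_x^2=O(N^{-2/3})$. A second application shows that dropping the quadratic term changes $\psi$ by $O(N^{-2/3})$ in the norm $\mathbb E\sum_xe^{-|x|}\|\cdot\|_x$.

So, up to an error that vanishes in $L^1$, $\sqrt N\nabla f(0,t)$ is a deterministic vector plus
$$Y=\sqrt N\int_0^t\langle k_{s,t},dM(s)\rangle .$$
Here $k_{s,t}$ is the kernel of $\nabla P$ composed with the propagator of $\mathcal L$. It is deterministic and smooth, and it decays exponentially together with its derivatives. The vector $Y$ is centred and has bounded fourth moment. Whatever the deterministic part, the expectation in the statement is therefore at least $\mathbb E\|Y\|_2^2-o(1)$.

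The covariance rate of $M(y)$ is $\sum_i\beta_i\eta_{i-1}f_i\,(e_i-e_{i-1})^{\otimes2}$. When this is tested against our kernel, $\eta_{i-1}f_i$ may be replaced by $a_{i-1}a_i\ge c$, with error $o(1)$. By Plancherel's theorem,
$$\mathbb E\|Y\|_2^2\ge c\int_{|\xi|\le c}|\xi|^2\int_0^t\|U_\xi(s,t)\|^2\,ds\,d\xi-o(1),\tag{4}$$
where $U_\xi$ is the propagator of $\dot\phi=Q(\phi,a)+\hat p(\xi)Q(a,\phi)$ on the plane of vectors with sum zero.

Let $A_\xi$ be this propagator over one period ending at $a(t)$. In amplitude-phase coordinates $A_0$ is a shear, and it is non-trivial because $\omega'\ne0$. Since $p$ is even, $A_\xi=A_0+O(|\xi|^2)$. So its trace $\mathsf t$ and determinant $\mathsf d$ are $2+O(|\xi|^2)$ and $1+O(|\xi|^2)$.

The traceless part of $A_\xi^n$ is $s_n$ times that of $A_\xi$, where $s_0=0$, $s_1=1$ and $s_{n+1}=\mathsf ts_n-\mathsf ds_{n-1}$. Hence $\|A_\xi^n\|\ge c|s_n|$. If $\sum s_n^2$ is finite, the recursion gives
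$$\sum_ns_n^2=\frac{1+\mathsf d}{(1-\mathsf d)(1+\mathsf d-\mathsf t)(1+\mathsf d+\mathsf t)}\ge c|\xi|^{-4}.$$
In the plane, $\int_{|\xi|\le c}|\xi|^{-2}d\xi=\infty$. For a fixed end point $a(t)$, the integral in (4) thus increases to infinity with $t$. By Dini's theorem, this holds uniformly in the end point. $\Box$

### 3.3 Regular points

A *window* is a disc $B(z,\ell)$ with $100\le\ell\le L$, equipped with the weights
$$w(y)=(1-|y-z|^2/\ell^2)_+^{3/2},\qquad\hat w=w/\langle w,1\rangle .$$
Fix a constant $K$, to be chosen in Section 5.

**Definition 3.2** *A point $(x,n)$ is* regular *if $n<0$, or if the following hold.*

*(R1) $\sum_{n\le k<n+\tau}N\mu(x,k)^2\le C_0\tau$, where $C_0-1$ bounds the conditional mean of each term.*

*(R2) $N\int_n^{n+2\tau}|\nabla f(x,t)|^2dt\ge K\cdot\#\{k\in[n,n+\tau):(x,k)\text{ is flat}\}-\tau$.*

*(R3) For all windows with $|z-x|\le1$ and all $t\in[n,n+2N^2]$,*
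$$\Big|\int_n^t\big\langle\hat w\,\nabla H(u\vee\tfrac1{\log N}),dM\big\rangle\Big|\le\ell^{-2}(t-n)+N^{-1/2}.$$

Given $\mathcal F_n$, each condition fails with probability smaller than any power of $N$.

* For (R1), apply Burkholder's inequality to the centred terms.
* For (R2), integrate the truncated variables of Proposition 3.1 over $[T,T+1]$, and apply Azuma's inequality along each residue class of $k$ modulo $T+1$.
* In (R3), the jumps and the variance rate are at most $C\log^2N/(N\ell^2)$. The exponential supermartingales with parameters $\pm N^{3/4}$ give half the stated bound for one window, except with probability $2\exp(-N^{1/4}/2)$. A grid of mesh $N^{-10}$ in $(z,\ell)$ then suffices, since integration by parts bounds the integral at a single vertex by $N^3$.

A *regular path* to $(z,t_*)$ is an $N^{-10}$-Lipschitz map $\pi:(-\infty,t_*]\to\mathbb R^2$ with $\pi(t_*)=z$, such that $(x,n)$ is regular whenever $|x-\pi(t)|\le3L$ and $|n-t|\le N$ for some $t\le t_*$.

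**Proposition 3.3** *Uniformly in $z$ and $t_*\ge0$, a regular path to $(z,t_*)$ exists with probability $1-o(1)$.*

**Proof:** Construct the process from rate one clocks. When the clock of a vertex rings, the vertex picks a neighbour according to $P$, and copies it with the appropriate probability.

Attach to $(x,n)$ the cylinder $B(x,N^3/3)\times[n,n+2N^2]$. Call the point *spoiled* if it is irregular, or if a time-ordered chain of picks in the cylinder links $B(x,2L)$ to the outside. The expected number of chains of length $k$ from a given vertex is at most $(2N^2)^k/k!$. So, given $\mathcal F_n$, a point is spoiled with probability at most $N^{-30}$. Moreover, this event is determined by $\mathcal F_n$ and the clocks and choices in the cylinder. By examining points in order of time, we see that $k$ points with disjoint cylinders are all spoiled with probability at most $N^{-30k}$.

Now consider the sites $(j,k)\in\mathbb Z^2$ with $k\ge0$ and $j+k$ even. Give $(j,k)$ the centre $(z+(jN^4,0),\,t_*-kN^{14})$. Declare it *closed* if a spoiled point lies within $2N^4$ in space and $2N^{14}$ in time of its centre. There are at most $CN^{22}$ candidate points. Hence any $k$ sites at mutual $\ell^\infty$ distance at least 5 are all closed with probability at most $N^{-k}$.

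The contour argument for oriented site percolation [3, Section 10] needs only this bound. It shows that with probability $1-o(1)$ there is an infinite open path from $(0,0)$ with steps $(\pm1,1)$. Interpolate linearly between its centres. $\Box$

## 4 The dynamics along a regular path

The arguments in this section are deterministic. We fix a regular path $\pi$, and consider only points within $2L$ in space and $N/2$ in time of its graph.

### 4.1 Rare species

An *entire solution* is a field of probability vectors $U$ on $\mathbb R^2\times\mathbb R$ that satisfies $\partial_tU=Q(U,F)$ with $F=p*U$, for almost every $y$. Since $Q$ is bilinear, the entire solutions form a compact set, where $U(\cdot,t)$ converges weakly and $F$ locally uniformly. Likewise, by (2) and (R1), any sequence of translates of $\eta$ with $N\to\infty$ has a subsequence that converges to an entire solution.

**Proposition 4.1** *There is an $\varepsilon_0>0$ such that an entire solution has $U_i\equiv0$ if either*

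*(a) $U_i(\cdot,t_0)$ vanishes on some disc for some $t_0$, or*

*(b) $\sup_tF_i(0,t)\le\varepsilon_0$.*

**Proof:** Take $i=2$. We ignore null sets. Since $\partial_tU_j\ge-U_j$, a zero of $U_j$ or $F_j$ is also a zero at all earlier times.

(a) Let $O$ be the largest open set on which $U_2(\cdot,t_0)=0$, and consider times $t\le t_0$. On $O$ we have $U_1F_2=0$. If $y\in O$ and $F_2(y,t_0)=0$, then $B(y,1)\subset O$.

On the remainder $O'$ of $O$ we have $U_1=0$, hence $U_0=1$ and $F_1=0$. So for $y\in O'$ and $y'\in B(y,1)$, we have $U_1(y',t)=0$ and $F_0(y',t)\ge p*1_{O'}(y')>0$. Thus $U_2(y',\cdot)$ is bounded and decays exponentially on $(-\infty,t_0]$, so it vanishes. Again $B(y,1)\subset O$.

It follows that $O=\mathbb R^2$, and Gronwall's inequality covers later times. By compactness, (a) has the following consequence.

$(*)$ If, along a sequence of entire solutions, $F_j$ tends to 0 at one point, or the mass of $U_j$ in one disc tends to 0 at one time, then both tend to 0 locally uniformly.

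(b) Suppose that there is a sequence with $U_2\not\equiv0$ and $\sup_tF_2(0,t)\to0$. By $(*)$, the mass of species 2 in $B(0,3)$ tends to 0 uniformly in time. The mean $q_j(t)$ of $U_j$ over $B_0=B(0,1/4)$ satisfies
$$\dot q_j\ge\big(c\,q_{j-1}-\sup\nolimits_{B_0}F_{j+1}\big)q_j.\tag{5}$$

Assume first that $\sup_tq_1\to0$. Far along the sequence, (5) gives $\dot q_1\ge cq_1$ at all times, so $q_1=0$ and $U_1\equiv0$. Then $\partial_tU_2\le-cU_2$ on $B_0$ at all times, so $U_2\equiv0$. This is a contradiction.

Otherwise, along a subsequence, $q_1$ reaches a fixed small level $c'$. By (5) it stays above this level, and by $(*)$ we have $F_1\ge c''$ on $B(0,2)$ from then on. There $\partial_tU_0\le U_2-\beta_1c''U_0$, so $\limsup_{t\to\infty}\sup_{B_0}F_0$ tends to 0 along the sequence. Now (5) makes $q_2$ grow without bound, which is impossible. $\Box$

We decrease $\varepsilon_0$ so that $H(a)\le1$ implies $\min_ia_i\ge2\varepsilon_0$. Compactness transfers Proposition 4.1 to the particle system.

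**Corollary 4.2** *(a) For every $\ell$ there is a $\delta>0$ such that $f_i(y,t)\ge\varepsilon_0$ implies $f_i\ge\delta$ on $B(y,\ell)\times[t-1,t+1]$.*

*(b) There is a $C_*\ge1$ such that if $f_i(y,\cdot)\le\varepsilon_0$ on $[t-C_*,t+C_*]$, then $f_i(\cdot,t)\le\varepsilon_0$ on $B(y,1)$.*

### 4.2 The amplitude of a window

The amplitude and the energy of a window are
$$X(t)=\langle\hat w,H(u(t))\rangle,\qquad\mathcal E(t)=\sum_xw(x)E(x,t).$$
We call the window *$\delta$-mixed* on $[t_1,t_2]$ if all $f_i\ge\delta$ on $B(z,\ell+20)\times[t_1-m,t_2]$. The next estimate is modelled on Moser's logarithmic inequality [11].

**Proposition 4.3** *If a window is $\delta$-mixed on $[t_1,t_2]$, with $0\le t_1\le t_2\le t_1+N^2$, then*
$$X(t_2)-X(t_1)\le\int_{t_1}^{t_2}\Big(\frac{C_1-c_1\mathcal E(t)}{\ell^2}+\frac{C_2}N\Big)dt+\ell^{-1/2}.$$
*Here $C_2\ge1$ depends on $\delta$, but $c_1$ and $C_1$ do not. None of them depends on $K$.*

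**Proof:** By (R1) and Proposition 2.1(c), for $|x-z|\le\ell+10$,
$$Z(x,t)^2\le C_\delta\tau/N,\qquad\int_{t_1}^{t_2}Z(x,t)^2dt\le C_\delta(t_2-t_1+\tau)/N.\tag{6}$$
By smoothing, it also follows that $|\langle\zeta,g\rangle|=o(1)$, uniformly over $g$ supported in $B(x,1)$ with bounded Lipschitz norm.

We split pairings with $\zeta$ by a smooth partition of unity subordinate to the discs $B(x,1)$. Call $x$ an *edge point* if it is within distance 10 of the boundary of the window. There are $O(\ell)$ edge points, and near them $w$ has Lipschitz norm $O(\ell^{-3/2})$.

To cancel the terms of order $N^{-1/2}$, we work with
$$\tilde X=\langle\hat w,H(u)+\nabla H(u)\cdot\zeta\rangle .$$
By the above and Proposition 2.1(b), $|\tilde X-X|=o(1)\ell^{-1/2}$.

Write $J(a,b)=j(a)\cdot b$. We have $j(a)\cdot a=0$ for all positive $a$, and hence $j'(a)[\zeta]\cdot a=-j(a)\cdot\zeta$. Up to $C_\delta N^{-10}$, the drift of $H(u)+\nabla H(u)\cdot\zeta$ is therefore
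$$\big(j(u)+j'(u)[\zeta]\big)\cdot f=J(u,Pu)+j(u)\cdot(P\zeta-\zeta)+j'(u)[\zeta]\cdot(f-u).\tag{7}$$
The martingale part of $\tilde X$ is bounded by (R3). We sum (7) with weight $w$.

In the first term, we group the contributions of each pair $y,y'$, where $w(y)\ge w(y')$. With $a=u(y)$ and $b=u(y')$, Proposition 1.2 gives
$$-w(y')\mathcal D+(w(y)-w(y'))J(a,b)\le-\tfrac12w(y')\mathcal D+C\big(\sqrt{w(y)}-\sqrt{w(y')}\big)^2.$$
Indeed, use $J\le C\sqrt{\mathcal D}$ if $w(y')\ge w(y)/2$, and $J\le1$ otherwise. The last terms sum to $O(1)$, since $\int|\nabla\sqrt w|^2$ is finite and independent of $\ell$. By chaining steps of length at most $1/2$,
$$D(x)\le CN^{-2}\sum_{y,y'\in B(x,5)}p(y-y')|u(y)-u(y')|^2.$$
Consequently $\langle w,J(u,Pu)\rangle\le C-2c_1\sum_xw(x)D(x)$, with constants that do not depend on $\delta$.

The other two terms in (7) give the pairing of $\zeta$ with
$$g=(P-1)(wj(u))+w\,j'(u)^{\mathsf T}(f-u).$$
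The edge points contribute $o(1)$ in total. If $x$ lies at distance $s\ge10$ inside the boundary, then (3) and Proposition 2.1 give
$$\|g\|_{C^2(B(x,1))}\le C_\delta w(x)\big(\Theta+\sqrt E+1/s\big).$$
Since $\sum_xw(x)/s^2\le C$, the terms with $1/s$ contribute at most $1+C_\delta\sum_xwZ^2$. For the others, Young's inequality gives
$$C_\delta\int_{t_1}^{t_2}Z(\Theta+\sqrt E)\,dt\le c_1\int_{t_1}^{t_2}E\,dt+C'_\delta\int_{t_1}^{t_2}Z^2dt+C'_\delta\sup Z,$$
where the last term accounts for the part of $\Theta$ that comes from times before $t_1$. Now substitute $D=E-Z^2-1/N$, apply (6), and divide by $\langle w,1\rangle\asymp\ell^2$, adjusting the constants. $\Box$

### 4.3 Windows of low energy

Regions of different amplitude oscillate at different speeds, and this costs energy. To make this precise, let $r=\ell^{0.62}$ and $C_3=10(4C_*+1)$.

**Proposition 4.4** *There are constants $\ell_1$ and $C$, independent of $\delta$, with the following property. Let a window with $\ell\ge\ell_1$ be $\delta$-mixed on an interval $I$ of length $C_3r$, and suppose that*
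$$|X-h_0|\le\sigma\ \text{ on }I,\qquad\int_I\mathcal E\,dt\le\ell^{0.02}|I|.$$
*Let $I'$ be the final part of $I$ of length $2r$. Then, for some $\kappa$ with $|\kappa-h_0|\le2\sigma$,*
$$\frac1{|I'|}\int_{I'}\langle\hat w,|H(u)-\kappa|\rangle\,dt\le C\ell^{-0.03}.\tag{8}$$

**Proof:** Choose a smooth $G$ with $G(h)=h$ for $|h-h_0|\le3\sigma$, such that $G'\ge0$ is supported in $(h_0-4\sigma,h_0+4\sigma)$. Put $g=G'/\omega'$ and $\Phi=G(H(v))$. Let $\theta\in\mathbb R/\mathbb Z$ be a smooth phase variable, so that $\dot\theta=\omega(H)$ along mean-field orbits.

By (3) and Proposition 2.1(a), $\partial_tv=Q(v,v)+O(\sqrt E)$. Evaluating $H$ and $\theta$ at $v$, on the support of $g(H)$ we get $\partial_tH=\epsilon$ and $\partial_t\theta=\omega(H)+\epsilon'$, with $\epsilon,\epsilon'=O(\sqrt E)$. In particular $|\nabla\Phi|+|\partial_t\Phi|\le C\sqrt E$. Direct differentiation gives
$$\nabla\Phi=\partial_t\big(g(H)\nabla\theta\big)-\nabla\big(g(H)\epsilon'\big)-g'(H)\big(\epsilon\nabla\theta-\epsilon'\nabla H\big).\tag{9}$$

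We first show that $G(H(u))$ is nearly constant. Let $[t-r,t+r]\subset I$ and $|y-z|\le\ell-2r$. Let $\bar\Phi(y,t)$ be the average of $\Phi$ against a smooth bump function rescaled to the cylinder $B(y,r)\times[t-r,t+r]$. Let $\bar E$ be the mean of $E$ on this cylinder. Integrating by parts in (9), we find
$$|\nabla\bar\Phi|\le C\big(r^{-1}\sqrt{\bar E}+\bar E\big)\le C(r^{-2}+\bar E).$$
On these cylinders $w\ge c(r/\ell)^{3/2}=c\ell^{-0.57}$, so their union carries unweighted energy at most $Cr\ell^{0.59}$. Put $\kappa(t)=\bar\Phi(z,t)$. Integration along the segment from $z$ to $y$ gives
$$|\bar\Phi(y,t)-\kappa(t)|\le Cr^{-2}(\ell+r\ell^{0.59})\le C\ell^{-0.03}.\tag{10}$$

Let $\mathbf P_t$ be the product of the weights $\hat w$ and the uniform distribution on $[t-r,t+r]$, with expectation $\mathbf E_t$. The complement of $B(z,\ell-3r)$ has $\mathbf P_t$-measure $O(\ell^{-0.95})$. Cover the rest by cylinders as above, with bounded overlap. On each of them, $w$ varies by a bounded factor. By the Poincaré inequality and (3), the $\mathbf P_t$-mean square distance between $G(H(u))$ and the cylinder averages $\bar\Phi$ is at most $Cr^2\ell^{0.02-2}=C\ell^{-0.74}$. With (10), this gives
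$$\mathbf E_t|G(H(u))-\kappa(t)|\le C\ell^{-0.03},\qquad\mathbf P_t\big(|G(H(u))-\kappa(t)|\ge\sigma/2\big)\le C\ell^{-0.74}.\tag{11}$$
Since $H\ge0$ and $X\le h_0+\sigma$, it follows that $\kappa(t)\le h_0+2\sigma$.

Next we bound $H(u)$ on the exceptional set. By (10), every cylinder contains a point at which $H(v)\le1$, and hence all $f_i>\varepsilon_0$. Let $y$ be any point of the window. If we had $f_i(y,\cdot)\le\varepsilon_0$ throughout the interval of radius $(4C_*+1)r$ around $t$, then repeated use of Corollary 4.2(b) would give $f_i\le\varepsilon_0$ on $B(y,3r)\times[t-r,t+r]$. This set contains a cylinder, so that is impossible.

Thus, by Corollary 4.2(a), the part of $I$ before $I'$ contains a unit interval on which $f_{i-1}(y,\cdot)\ge c$, followed by one on which $f_i(y,\cdot)\ge c$. The chain that defines $u(y,\cdot)$ can use these to reach state $i$ from any state, and its rates are at most 1. So $u_i(y,\cdot)\ge ce^{-Cr}$ on $I'$. (If $m\le C_3r$, this follows directly from $u_i\ge\rho_ie^{-m}$.)

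Hence $H(u)\le Cr$ in the window during $I'$. Take $t$ to be the midpoint of $I'$, and $\kappa=\kappa(t)$. The exceptional set in (11) contributes at most $Cr\ell^{-0.74}=C\ell^{-0.12}$ to $\mathbf E_tH(u)$. As $X\ge h_0-\sigma$, this forces $\kappa\ge h_0-2\sigma$. Outside the exceptional set we then have $G(H(u))=H(u)$, and (8) follows from (11). $\Box$

## 5 A barrier principle

### 5.1 The barrier

Let $\pi$ be a regular path to $(z_*,t_*)$, and let $\ell_0$ be a large constant. Call a window *admissible* at time $t$ if $\ell\ge\ell_0$ and it is contained in $B(\pi(t),L)$. We allow small windows a slightly higher amplitude than large ones, namely
$$h(\ell)=h_0+\ell^{-0.01}.$$

**Proposition 5.1** *For every sufficiently large $\ell_0$ there are $\delta$ and $K$ such that, for large $N$ and all $t\le t_*$, every admissible window has $X(t)<h(\ell)$, and all $f_i(\cdot,t)\ge\delta$ on $B(\pi(t),L+30)$.*

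**Proof:** The constants are chosen in the order $\ell_0,\delta,C_2,K,N$. Both claims hold for $t\le0$, when $u=\rho$.

The bound on $f$ persists as long as $X\le h(\ell)$ for all admissible windows. Indeed, suppose that both hold up to time $t$. In an admissible window of radius $\ell_0$, Jensen's inequality gives $\langle\hat w,u_i\rangle\ge2\varepsilon_0$. By (6),
$$\langle\hat w,f_i\rangle=\langle\hat w,u_i\rangle+O(1/\ell_0)+o(1)\ge\varepsilon_0.$$
Corollary 4.2(a), with radius $2\ell_0+40$, provides a $\delta$ for which the bound on $f$ extends to time $t+1$.

Now suppose that $t_2$ is the first time at which some admissible window $B(z,\ell)$ has $X=h(\ell)$. We keep this window fixed. During $[t_2-N^2,t_2]$ the path moves by at most $N^{-8}$. On this interval, every window that is admissible at $t_2$ is therefore $\delta$-mixed, and exceeds its barrier by at most $N^{-7}$.

Let $t_1$ be the last time before $t_2$ at which $X=h(\ell)-\ell^{-0.1}$, or $t_2-N^2$ if that is later. Then $t_1\ge0$, and $|X-h_0|\le\sigma$ on $[t_1,t_2]$. We claim that every interval $I\subset[t_1,t_2]$ of length $C_3r$ satisfies
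$$c_1\int_I\mathcal E\,dt\ge2(C_1+C_2\ell^2/N)|I|.\tag{12}$$
Since $\ell\ge\ell_0$ and $\ell^{1.98}\le N^{0.992}$, this is true if $\int_I\mathcal E>\ell^{0.02}|I|$. Otherwise Proposition 4.4 applies, and we distinguish two cases.

*Case 1: $\ell\le L/2$.* Put $\vartheta=\ell^{-0.012}$ and $\ell'=(1+\vartheta)\ell$. By moving $z$ at most $\vartheta\ell$ towards $\pi(t_2)$, we obtain a window of radius $\ell'$ that is admissible at $t_2$. Its weights satisfy $\hat w'\le C\hat w$ on $B(z,(1-\vartheta)\ell)$, and have total mass $O(\vartheta^{5/2})=O(\ell^{-0.03})$ elsewhere.

By (8), $\kappa\ge h(\ell)-C\ell^{-0.03}$. By (8) again and $H\ge0$, the mean amplitude of the larger window over $I'$ is at least $h(\ell)-C\ell^{-0.03}$. But $h(\ell)-h(\ell')\ge c\ell^{-0.022}$, so the larger window exceeds its barrier by more than $N^{-7}$. This case cannot occur.

*Case 2: $\ell>L/2$.* The mean of $E$ over $B(z,3\ell/4)\times I$ is now at most $CN^{-0.99}$. By Markov's inequality, all but a fraction $o(1)$ of the points $(x,n)\in B(z,\ell/2)\times I'$ satisfy
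$$\sum_{|x'-x|\le2m}\int_{n-m}^{n+1}E(x',t)\,dt\le N^{-0.9}.$$
For such a point, Proposition 2.1 and (6) give $\|\eta(n)-u(x,n)\|_{x'}\le C_\delta mN^{-0.45}$ whenever $|x'-x|\le m$. They also show that $H(u)$ varies by $o(1)$ on $B(x,1)\times[n,n+1]$. By (8), all but a fraction $o(1)$ of the points are therefore flat.

Divide $I'$ into intervals of length $\tau$, discard the last few, and sum (R2) over these intervals and over $x\in B(z,\ell/2)$. Since $|\nabla f|^2\le CE$, we get
$$\int_I\mathcal E\,dt\ge c(K-2)\,|I|\,\ell^2/N.$$
As $\ell^2/N\to\infty$, this implies (12) once $K$ is large in terms of $C_2$. The claim is proved.

Cover $[t_1,t_2]$, apart from a remainder shorter than $C_3r$, by disjoint intervals $I$. Proposition 4.3 and (12) give
$$X(t_2)-X(t_1)\le-(t_2-t_1)/N+2\ell^{-1/2}.$$
But either the left-hand side equals $\ell^{-0.1}$, or $t_2-t_1=N^2$ and it is at least $-N^{-7}$. Both are impossible. $\Box$

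### 5.2 The proof of Theorem 1.3

Let $z\in\Lambda$ and $t\ge0$, and consider the window $B(z,\ell_0)$. By Propositions 3.3 and 5.1 and by (6), with probability $1-o(1)$ we have $X(t)\le2h_0$, and $f=Pu+o(1)$ in the window. Pinsker's inequality $|a-\rho|^2\le2H(a)$ now yields, for large $\ell_0$ and $N$,
$$\mathbb E\langle\hat w,|f(t)-\rho|\rangle\le2\sqrt{h_0}+O(1/\ell_0)+o(1)\le3\sqrt{h_0},$$
uniformly in $z$ and $t$.

Average the law of the process over long time intervals and over large boxes of translations, and let $\nu$ be a limit point. It is translation invariant, and it is stationary because the process is Feller. Moreover, $\int|f(0)-\rho|\,d\nu\le3\sqrt{h_0}$.

Let $\mathcal A$ be the event that every species occupies infinitely many vertices. By translation invariance, a species that is present is almost surely present infinitely often. Hence
$$\nu(\mathcal A^c)\le3\sqrt{h_0}/\min_i\rho_i.$$
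The process cannot leave $\mathcal A^c$, so by stationarity it almost surely does not leave $\mathcal A$ either. For small $h_0$, the measure $\nu_R=\nu(\cdot\mid\mathcal A)$ is thus well defined, stationary and translation invariant, and the species coexist. Letting $h_0$ tend to 0 sufficiently slowly as $R\to\infty$ gives the second assertion. $\Box$

## 6 Final remarks

The dimension matters. In the plane the cost $\int|\nabla\sqrt w|^2$ of localising to a window is bounded, and the integral in (4) just diverges. In three or more dimensions our lower bound for that integral is finite, and we cannot conclude that desynchronisation outweighs the direct effect of the noise.

Condition (1) was used only in Proposition 1.2. The smoothness of $p$ was used to test the error $\zeta$ against functions of $u$ and $f$. We expect Theorem 1.3 to hold for all positive rates, and for the uniform kernel on a square, but we have not proved this.

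Finally, the compactness argument of Section 4.1 gives no explicit bound on $R$. Coexistence for the nearest-neighbour model remains open.

## References

[1] R. Abta, M. Schiffer and N. M. Shnerb, Amplitude-dependent frequency, desynchronization, and stabilization in diffusive metapopulation dynamics. *Phys. Rev. Lett.* 98 (2007), 098104.

[2] M. Bramson and D. Griffeath, Flux and fixation in cyclic particle systems. *Ann. Probab.* 17 (1989), 26–45.

[3] R. Durrett, Oriented percolation in two dimensions. *Ann. Probab.* 12 (1984), 999–1040.

[4] R. Durrett, Coexistence in stochastic spatial models. *Ann. Appl. Probab.* 19 (2009), 477–496.

[5] R. Durrett, Spatial evolutionary games with small selection coefficients. *Electron. J. Probab.* 19 (2014).

[6] R. Durrett and S. Levin, Spatial aspects of interspecific competition. *Theor. Popul. Biol.* 53 (1998), 30–43.

[7] R. Durrett and C. Neuhauser, Particle systems and reaction-diffusion equations. *Ann. Probab.* 22 (1994), 289–333.

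[8] E. Foxall and H. Lyu, Clustering in the three and four color cyclic particle systems in one dimension. *J. Stat. Phys.* 171 (2018), 470–483.

[9] A. Gillett, R. Meester and M. Nuyens, Bounds for avalanche critical values of the Bak-Sneppen model. arXiv:math/0508167 (2005).

[10] R. Meester and D. Znamenski, Limit behavior of the Bak-Sneppen evolution model. *Ann. Probab.* 31 (2003), 1986–2002.

[11] J. Moser, A Harnack inequality for parabolic differential equations. *Comm. Pure Appl. Math.* 17 (1964), 101–134.

[12] K. Tainaka, Lattice model for the Lotka-Volterra system. *J. Phys. Soc. Japan* 57 (1988), 2588–2590.
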